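\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sS}{\mathsf S}
\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\title[Bispectral sequences]{Bispectral sequences and the Bochner--Krall
problem for arbitrary finite recurrences}
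\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We classify the sequences of functions that are eigenfunctions of a
differential operator and satisfy a finite recurrence for multiplication
by some nonconstant function. Both orders are arbitrary, and the
eigenvalues and recurrence coefficients are rational in the index. Up to
a change of variable and a gauge factor, the solutions are exactly the
Darboux transforms of three explicit types of sources. For polynomial
sequences rationality is automatic, and we solve the Bochner--Krall
problem with the multiplier $x$ replaced by any nonconstant polynomial.
There are five families of sources, among them the Konhauser polynomials
and a fourth-order family with quadratic eigenvalues. Rationality is also
automatic for three-term recurrences. In that case every solution,
polynomial or not, is a Darboux transform of a solution of order at most two.
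\end{abstract}
\maketitle
\tableofcontents

\section{The discrete--continuous bispectral problem}

Bochner found the polynomial eigenfamilies of second-order differential
operators \cite{bochner}, and Krall asked for the orthogonal ones in every
order \cite{krall}. Castillo and Shapiro answered Krall's question. In
large degrees, a monic eigenfamily with a three-term recurrence is the
canonical basis, a classical family, or a Darboux transform of a Laguerre
or Jacobi family \cite[Theorem~4.1]{cs}. Castillo then treated recurrences
$xP_n=P_{n+1}+\sum_{j=0}^db_j(n)P_{n-j}$ of any length, as proposed by
Horozov, Shapiro and Tater \cite[Problem~2]{hst}. The longer recurrences
belong to Darboux transforms of families constructed by Horozov
\cite[Theorem~1.1]{castillo}, \cite{horozov}. These two theorems are the
closest earlier results. Both assume that the eigenfunctions are
polynomials, that the operator has polynomial coefficients, and that the
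recurrence represents multiplication by $x$.

Each assumption excludes known examples. The Krall--Hermite and
Krall--Bessel polynomials \cite{ghh} and the Laguerre-type polynomials of
Dur\'an and de la Iglesia \cite{ddi} have recurrences for multipliers of
higher degree. Exceptional polynomials require operators with poles
\cite{ggm}; for their recurrences see \cite{grunbaum}. Gr\"unbaum and
Haine studied the three-term problem without polynomiality, and solved
it in order two \cite{gh97}. They expected Darboux transformations to
account for all higher orders \cite{gh96}. Haine and Iliev \cite{hi} and
Gr\"unbaum and Yakimov \cite{gy} constructed such transforms, and
\cite{gy} conjectures that the known tridiagonal examples are exhaustive.
All of these are instances of the discrete--continuous form of the
bispectral problem of Duistermaat and Gr\"unbaum \cite{dg}.

We remove the three assumptions together. Theorem~\ref{thm:main} solves
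the discrete--continuous problem for operators of arbitrary orders whose
dependence on the index is rational. Theorem~\ref{thm:poly} extends the
classifications of \cite{cs,castillo} to every polynomial multiplier and
to operators with rational coefficients. Theorem~\ref{thm:rec} extends
them to nonpolynomial eigenfunctions. The last two theorems make no
rationality assumption on the index.

The proof draws on several known ideas. The commutator condition comes
from \cite{dg}, and the exchange of Darboux factors from \cite{bhy96}.
The reflection of the index appears in \cite{gy} and
\cite[Lemma~3.8]{cs}. The curves $(\lambda(n),\lambda(n+j))$ and their
coincidences appear in \cite[Section~2]{castillo}, and the resulting rings
resemble the Galois rings of \cite{fo}. Our passage from a graded algebra
to a generalized Weyl algebra is in the spirit of \cite{br}. The
reduction of orders follows Dixmier \cite{dixmier}, Makar-Limanov
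\cite{ml}, and Bavula and Jordan \cite{bj}; compare \cite{bw}.
Automorphisms were used to construct bispectral operators in
\cite{bhy97,horozov}. The relations \eqref{eq:rel} are those of
deformations of Kleinian singularities of type $D$ \cite{levy,castellan},
and in type $D_3$ they define the Hahn algebra \cite{glz}.

\subsection{The classification problem}
Functions are meromorphic on a domain in $\C$, which we may shrink.
Differential operators have such functions as coefficients, and
$\partial=d/dx$.

\subsubsection*{Shifts and eigenvalue equations}
We identify two sequences $\psi=(\psi_n(x))$ that agree for all large $n$.
Put $(T\psi)_n=\psi_{n+1}$, and let $\cE=\C(n)[T,T^{-1}]$ be the algebra
of rational difference operators. Its action commutes with that of
differential operators. The \emph{shifts} of $\sum m_j(n)T^j$ are the $j$
with $m_j\ne0$. Largest shifts add under products, and so do smallest shifts.

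A sequence is \emph{bispectral} if $\psi_n\ne0$ for all large $n$ and
\begin{equation}\label{eq:bisp}
 L\psi=\lambda(n)\psi,\qquad J\psi=\Theta(x)\psi .
\end{equation}
Here $L$ is a differential operator, $J\in\cE$, and both
$\lambda\in\C(n)$ and the function $\Theta$ are nonconstant.

\subsubsection*{Darboux transformations}
Let $H\sigma=\mu(n)\sigma$, and let $K'K=\pi(H)$ for differential
operators $K,K'$ and a nonconstant polynomial $\pi$. We then call $K$ a
\emph{Darboux factor} of $H$. For $0\ne\rho\in\C(n)$, the Darboux
transform $\psi=\rho K\sigma$ satisfies $KK'\psi=\pi(\mu)\psi$.

\begin{problem}
Find all bispectral sequences, and all polynomial ones, up to Darboux
transformations.
\end{problem}

The operators that act on $\psi$ in both variables form an algebra. On
the difference side it localizes either to a skew Laurent ring or to the
invariants of a reflection. One Darboux transformation removes all
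accidental poles and leaves a deformation of a Kleinian singularity of
type $A$ or $D$. The commutator with $\Theta$ is locally nilpotent. This
excludes $D_N$ for $N\ge4$ and determines the operators in the other cases.

Section~\ref{sec:sources} states the general theorem, and
Section~\ref{sec:proof} proves it. Sections~\ref{sec:poly} and
\ref{sec:rec} treat polynomials and recurrences for $x$.
Section~\ref{sec:end} discusses the scope of the results.

\section{The general classification}\label{sec:sources}

\subsection{Triples and moves}
A \emph{triple} consists of differential operators $(h,Y,G)$ with
\[
 [h,Y]=Y,\qquad [h,G]=-G,\qquad YG=a(h),
\]
where $h$ is nonscalar and $a$ is a nonzero polynomial, of degree $\ell$.
Then $GY=a(h+1)$. The algebra of the triple has a basis formed by the
$h^iY^j$ with $j\ge0$ and the $h^iG^j$ with $j>0$. The derivations $\ad Y$
and $\ad G$ are locally nilpotent on it.

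A \emph{$G$-move} applies the automorphism $\exp\ad(cG^m/m)$, $m\ge1$.
It fixes $G$ and replaces $h$ by $h+cG^m$. A \emph{$Y$-move} is defined in
the same way from $Y$. The \emph{flip} replaces $(h,Y,G)$ by $(-h,G,Y)$.
The \emph{standard triple} in a variable $z$ is
\[
 (\theta_z,\ z,\ G_0),\qquad \theta_z=z\partial_z,\quad G_0=z^{-1}a(\theta_z).
\]
A triple is \emph{admissible} if it comes from a standard triple by
finitely many moves and flips.

\subsection{Sources and classification}
Fix an integer $\kappa\ge1$ and $n_*\in\C$, and put $\nu=(n-n_*)/\kappa$.
A \emph{source} is a sequence $\sigma$ of nonzero functions of $z$,
together with an operator $H$, of one of the following types.
\begin{enumerate}[leftmargin=3em]
\item[$A$:] There is an admissible triple $(H,Y,G)$ with
\[
 H\sigma=\nu\sigma,\qquad Y\sigma\in\C(n)T^\kappa\sigma,\qquad
 G\sigma\in\C(n)T^{-\kappa}\sigma.
\]
\item[$D_2$:] For constants $(b,c,c_0)\ne(0,0,0)$,
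\[
 H=(z^2-c)\partial_z^2+z\partial_z+\frac{2bz+c_0}{z^2-c},\qquad X=z.
\]
\item[$D_3$:] For an admissible triple with
$a(h+\frac12)=h^4+a_2h^2+a_1h+a_0$,
\[
 H=Y+G-2h^2-a_2-\tfrac14,\qquad X=h.
\]
\end{enumerate}
In types $D_2$ and $D_3$ we require $H\sigma=\nu^2\sigma$ and
$X\sigma=M\sigma$, where $M\in\cE$ has shifts in $\{-\kappa,0,\kappa\}$.

Each of these operators $H$ has sources. In type $A$, take any nonzero
solution of $H\sigma_0=\nu_0\sigma_0$ with $\nu_0$ generic, and put
$\sigma_n=Y^n\sigma_0$. For the other types see the end of
Section~\ref{sec:proof}.

\begin{theorem}\label{thm:main}
A sequence $\psi$ is bispectral if and only if, locally in $x$,
\begin{equation}\label{eq:main}
 \psi_n(x)=\rho(n)\,g(x)^{-1}\,(K\sigma_n)(z(x))
\end{equation}
for all large $n$. Here $(\sigma,H)$ is a source, $K\in\C(z)[\partial_z]$
is a Darboux factor of $H$, $0\ne\rho\in\C(n)$, $g$ is a nonzero function,
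and $z(x)$ is nonconstant.

Given \eqref{eq:bisp}, the source can be chosen so that $\Theta$ is a
polynomial in $z$, or a Laurent polynomial in type $A$ with $\ell=0$, and
$\Theta\sigma=J_0\sigma$, where $J_0\in\cE$ has the same extreme shifts as $J$.
\end{theorem}

\subsubsection*{An example}
The Bessel functions $\sigma_n=J_\nu(1/z)$, with $\kappa=1$, form a source
of type $D_2$. Indeed, $(\theta_z^2+z^{-2})\sigma_n=\nu^2\sigma_n$ and
$2\nu z\sigma_n=\sigma_{n+1}+\sigma_{n-1}$. In general, type $D_2$ gives
hypergeometric equations for $c\ne0$ and confluent ones for $c=0$.

\section{Proof of the general classification}\label{sec:proof}

We prove Lemmas~\ref{lem:fourier}--\ref{lem:Dtypes} and deduce
Theorem~\ref{thm:main} from them.

\subsection{The Fourier algebra}
Let $\psi$ satisfy \eqref{eq:bisp}. For large $n$ the $\psi_n$ have
distinct eigenvalues, so they are linearly independent. If $0\ne M\in\cE$,
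the functions $(M\psi)_n$ therefore span an infinite-dimensional space,
and no nonzero differential operator annihilates $M\psi$.

Let $\cF$ be the algebra of differential operators $D$ such that
$D\psi=D^\flat\psi$ for some $D^\flat\in\cE$. The map $D\mapsto D^\flat$ is
well defined and injective, and it reverses products. Let $\cF_0$ be the
algebra of functions in $\cF$, and $\KK$ its field of fractions.

\begin{lemma}\label{lem:fourier}
\begin{enumerate}[label=(\roman*)]
\item The eigenvalue $\lambda$ is a polynomial.
\item There is $\delta\in\cF$ of order one with $\cF\subset\cR:=\KK[\delta]$.
For $D\in\cR$ there are nonzero $f_1,f_2\in\cF_0$ with $f_1D,Df_2\in\cF$.
\item The $\cR$-module $\cE\cR\psi$ is torsion-free. If
$\cN_1\subset\cN_2$ are finitely generated submodules of rank one, both
stable under $\mu\in\C[n]$, then $\pi(\mu)\cN_2\subset\cN_1$ for some
polynomial $\pi\ne0$.
\item Suppose $\phi=\rho_1K_1\psi$ and $\psi=\rho_2K_2\phi$, with
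$\rho_i\in\C(n)$ and $K_i\in\cR$. If $f_1,f_2\in\cF_0$ and
$f_1K_1,K_2f_2\in\cF$, then
\begin{equation}\label{eq:exchange}
 f_1f_2\phi=\rho_1(f_1K_1)^\flat(K_2f_2)^\flat\rho_2\,\phi .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $r=\ord L\ge1$. Since $\Theta$ is nonconstant, $J$ has an extreme
shift $j\ne0$. From $\ad_\Theta^{r+1}L=0$ we get $\ad_J^{r+1}\lambda=0$.
The coefficient of $T^{(r+1)j}$ shows that the $(r+1)$st difference of
$\lambda$ with step $j$ vanishes. Hence $\lambda$ is a polynomial.

(ii) Take $\delta=\ad_\Theta^{r-1}L$. Then $[\delta,\cF_0]\subset\cF_0$. If
$D\in\cF$ has order $m$, both $\ad_\Theta^mD$ and $[\delta,\Theta]$ lie in
$\cF_0$. So the leading coefficient of $D$ is a $\KK$-multiple of that of
$\delta^m$, and induction on $m$ gives $D\in\cR$. For the second assertion,
write the coefficients on the left or on the right and clear denominators.

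(iii) By (ii), every $v\in\cE\cR\psi$ satisfies $fv=M\psi$ with
$0\ne f\in\cF_0$ and $M\in\cE$. If $Dv=0$ with $D\ne0$, then $M=0$, so $v=0$.
The quotient $\cN_2/\cN_1$ has finite dimension over $\KK$. Let $\pi$ be
the monic minimal polynomial of $\mu$ on it. The commutator of $\delta$
with $\pi(\mu)$ is an annihilating polynomial of smaller degree. Thus
$\pi$ has constant coefficients.

(iv) The operator $K_2$ annihilates $(K_2f_2)^\flat\rho_2\phi-f_2\psi$,
which is therefore zero by (iii). Now apply $\rho_1(f_1K_1)^\flat$.
\end{proof}

The ring $\cR$ is a left and right principal ideal domain, so its finitely
generated torsion-free modules are free. Put $V=\C(n)\cR\psi$. For a
function $f(\nu)$ write $\bar f(\nu)=f(-\nu)$.

\begin{lemma}\label{lem:two}
There are $\kappa$, $\nu=(n-n_*)/\kappa$ and $\sS=e(n)T^\kappa\in\cE$ such
that $V$ is stable under $\cE_\kappa=\C(\nu)[\sS,\sS^{-1}]$, and one of the
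following two cases holds.
\begin{enumerate}
\item[(A)] We put $\cB=\cE_\kappa$, $W=V$ and $\zeta=\nu$.
\item[(D)] The involution $\iota(f\sS^j)=\bar f\sS^{-j}$ of $\cE_\kappa$
is compatible with an $\cR$-linear involution $\iota$ of $V$ that fixes
$\psi$. We let $\cB$ and $W$ be the invariants in $\cE_\kappa$ and $V$, and
put $\zeta=\nu^2$.
\end{enumerate}
In either case $\cF^\flat\subset\cB$, the module $W$ has rank one over
$\cR$, and its elements have the form $\rho K\psi$ with $\rho\in\C(\zeta)$
and $K\in\cR$.
\end{lemma}

\begin{proof}
Put $\cS=\C(\lambda)\cF^\flat$. For $M\in\cF^\flat$, the left
$\C(\lambda)$-space $\C(\lambda)M\C[\lambda]$ is finite-dimensional. Right
multiplication by a nonzero polynomial in $\lambda$ is therefore bijective
on it. Thus $\cS$ is a ring, and a submodule of $\cE$ over
$\C(\lambda)\otimes\C(\lambda)$.

This algebra acts on $\C(n)T^j$ through the field
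$\C(\lambda(n),\lambda(n+j))$. For $j\ne0$ that field is $\C(n)$, because
its index divides both $\deg\lambda$ and $\deg\lambda-1$. So $\C(n)T^j$ is
simple for $j\ne0$. Only $\C(n)T^0$ is annihilated by
$\lambda\otimes1-1\otimes\lambda$. An isomorphism
$\C(n)T^j\cong\C(n)T^{j'}$ with $j\ne j'$ gives an automorphism of $\C(n)$
that fixes $\lambda(n)$ and sends $\lambda(n+j)$ to $\lambda(n+j')$. It has
the form $n\mapsto\omega n+c$ with $\omega$ a root of unity, and
$\lambda(n+j')=\lambda(n+j/\omega)$. Hence $j'=-j$, and the automorphism is
the unique reflection $n\mapsto2n_*-n$ preserving $\lambda$. Consequently
\[
 \cS=\bigoplus_{j\ge0}\cS_j,\qquad
 \cS_j=\cS\cap\bigl(\C(n)T^j+\C(n)T^{-j}\bigr).
\]

\emph{(A) Suppose that $\cS$ contains some $fT^j\ne0$ with $j\ne0$.}
Then it contains $\C(n)T^j$, so there are nonzero $D_1,D_2\in\cF$ with
$D_2^\flat=nD_1^\flat$. Thus $D_1(n\psi)=D_2\psi$, and $V$ has rank one.
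The module $\cN=\C[n]\cR\psi$ is finitely generated, because
$\lambda\psi=L\psi$. Lemma~\ref{lem:fourier}(iii) gives
$\pi(\lambda)\cN\subset\cR\psi$, hence the stated form of the elements of $V$.

Let $i$ be a shift of some $M\in\cF^\flat$. Vandermonde inversion expresses
$T^i$ as a left $\C(n)$-combination of the operators $M\lambda^m$. Hence
$T^iV\subset V$. Lemma~\ref{lem:fourier}(iii), applied to
$T^i\cN\subset\cN+T^i\cN$, gives $T^iV=V$. Let $\kappa$ be the greatest
common divisor of all these shifts, and take $\sS=T^\kappa$, $\nu=n/\kappa$.

\emph{(D) Suppose that there is no such element.}
Then the reflection exists, and we denote it by a bar. Each nonzero
$\cS_j$ with $j>0$ is the graph of an isomorphism:
\[
 \cS_j=\{fT^j+\bar fc_jT^{-j}:f\in\C(n)\},\qquad c_j\ne0.
\]
There is at least one, since $J\notin\C(n)$. Multiplying the elements
$T^j+c_jT^{-j}$ shows that the indices that occur are closed under sums and
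positive differences. So they are the positive multiples of some
$\kappa$, and $c_{m\kappa}T^{-m\kappa}=(c_\kappa T^{-\kappa})^m$. Put
$\nu=(n-n_*)/\kappa$ and write $c_\kappa=c(\nu)$.

From $\cS_0\cS_\kappa\subset\cS_\kappa$ we get $\cS_0\subset\C(\nu^2)$.
From $\cS_\kappa\cS_\kappa\subset\cS$ we get
$fc(\nu+1)+\bar fc(\nu)\in\cS_0$ for every $f$. This expression is even for
all $f$ only if $c(\nu+1)=c(-\nu)$, and then it runs through $\C(\nu^2)$.
As $c$ is an even function of $\nu-\frac12$, we can write
$1/c(\nu)=e(\nu-1)e(-\nu)$. For $\sS=eT^\kappa$ this says
$\sS^{-1}=\bar ecT^{-\kappa}$. Thus $\cS=\cB$.

The module $W=\C(\lambda)\cR\psi$ has rank one and is stable under $\cB$.
Since $\cE_\kappa=\cB\oplus\nu\cB$, we have $V=W+\nu W=\cE_\kappa W$. The
sum is direct, because multiplication by an element of $\cF_0$ turns a
relation $w_1=\nu w_2$ into $M_1=\nu M_2$ with $M_i\in\cB$. Define
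$\iota=1$ on $W$ and $\iota=-1$ on $\nu W$.
\end{proof}

\subsection{The Darboux transformation}
Order $\C$ by real parts, and by imaginary parts when the real parts
agree; write $\prec$ for this order. Let $O_p$ be the local ring of
$\C[\nu]$ at $p$. Put
\[
 \cN=\C[\nu]\cR\psi,\qquad \Lambda_p=O_p\cN\subset V .
\]
Since $\lambda\psi=L\psi$, the module $\cN$ is finitely generated over
$\cR$ and also over $\KK[\nu]$. It has infinite dimension over $\KK$, so
$(\nu-p)\cN\ne\cN$. Therefore
\begin{equation}\label{eq:nondiv}
 f\in\C(\nu),\quad f\Lambda_p\subset\Lambda_p
 \quad\Longrightarrow\quad f\in O_p .
\end{equation}
Both $\cN$ and $\sS\cN$ are finitely generated over $\cR$ and span $V$ over
$\C(\nu)$. So a nonzero polynomial multiplies each into the other, and
$\sS\Lambda_{p+1}=\Lambda_p$ for all but finitely many $p$. Define
\[
 \Lambda_p^\pm=\sS^j\Lambda_{p+j}\quad(\pm j\gg0),\qquad
 \Lambda'_p=\begin{cases}\Lambda_p^+,&p\succeq0,\\
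 \Lambda_p^-,&p\prec0.\end{cases}
\]
Then $\sS\Lambda_{p+1}^\pm=\Lambda_p^\pm$, and \eqref{eq:nondiv} holds for
$\Lambda_p^\pm$. Moreover $\Lambda'_p=\Lambda_p$ for all but finitely many
$p$. The integers
\[
 d^\pm(p)=\min\{e:(\nu-p)^e\Lambda_p^\pm\subset\Lambda_p^\mp\}
\]
depend only on $p$ modulo $\Z$, and vanish outside finitely many classes. Put
\[
 \cN'=W\cap\bigcap_p\Lambda'_p,\qquad
 \cA=\{M\in\cB:M\cN'\subset\cN'\}.
\]

\begin{lemma}\label{lem:darboux}
We have $\cN'=\cR\sigma$ for some $\sigma$ with $\sigma_n\ne0$ for large
$n$. The rule $M\sigma=M^\sharp\sigma$ defines an injective map
$\cA\to\cR$ that reverses products. Put $H=\zeta^\sharp$. Then
$\cA\cap\C(\nu)=\C[\zeta]$, and $\psi=\rho K\sigma$ with $\rho\in\C(n)$ and
a Darboux factor $K\in\cR$ of $H$. There is a nonzero $f\in\cF_0$ with
$f\cF_0\subset\cA^\sharp$.
\end{lemma}

\begin{proof}
For a suitable nonzero $\pi\in\C[\zeta]$ we have $\pi\psi\in\cN'$ and
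$\pi\cN'\subset\cN$. So $\cN'$ is finitely generated of rank one, hence
free on some $\sigma$. By Lemma~\ref{lem:two}, $\sigma=\rho_1K_1\psi$ with
$\rho_1\in\C(\zeta)$. Also $\psi=\pi^{-1}K\sigma$ for some $K\in\cR$. The
$\sigma_n$ are nonzero eigenfunctions of $H$ with distinct eigenvalues for
large $n$. This gives the injectivity, and $\ord H>0$.

If $\cA\cap\C(\nu)$ contained a function with a finite pole, it would
contain some $1/(\zeta-c)$. Then $H-c$ would be invertible in $\cR$, which
is impossible. Since $K_1K\sigma=(\pi/\rho_1)\sigma$, it follows that
$K_1K$ is a nonzero polynomial in $H$, and so is $HK_1K$. Thus $K$ is a
Darboux factor.

Choose $f_1,f_2$ as in Lemma~\ref{lem:fourier}(iv), with $K_2=K$, and put
$f=f_1f_2$. We may multiply $f_2$ by any element of $\cF_0$. The difference
operator in \eqref{eq:exchange} lies in $\cB$ and maps $\sigma$ into
$\cR\sigma$, so it lies in $\cA$.
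\end{proof}

\begin{lemma}\label{lem:A}
In case \textup{(A)}, the algebra $\cA^\sharp$ is generated by a triple
$(H,Y,G)$ with $Y\sigma\in\C(\nu)\sS\sigma$ and
$G\sigma\in\C(\nu)\sS^{-1}\sigma$. The roots of its polynomial $a$ satisfy
$0\preceq p\prec1$.
\end{lemma}

\begin{proof}
Since $\nu\in\cA$, the algebra $\cA$ is graded by the shift. We have
$O_p\cN'=\Lambda'_p$, so $f\sS^j\in\cA$ exactly when
$f\sS^j\Lambda'_{p+j}\subset\Lambda'_p$ for all $p$. For $j>0$ this says
that $f$ has order at least $d^+(p)$ at each $p$ with $p\prec0\preceq p+j$,
and is regular elsewhere. The case $j<0$ is symmetric. Put
\[
 A_+=\prod_{-1\preceq p\prec0}(\nu-p)^{d^+(p)},\qquad
 A_-=\prod_{0\preceq p\prec1}(\nu-p)^{d^-(p)}.
\]
The coefficient of $(A_\pm\sS^{\pm1})^j$ has exactly the least permitted
orders. So the component of shift $\pm j$ is $\C[\nu](A_\pm\sS^{\pm1})^j$.
Take $Y=(A_+\sS)^\sharp$, $G=(A_-\sS^{-1})^\sharp$ and
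$a(\nu)=A_-(\nu)A_+(\nu-1)$.
\end{proof}

\begin{lemma}\label{lem:D}
In case \textup{(D)}, there are $b\in\C$ and a nonzero $A\in\C(\nu)$, with
zeros and poles only in $-1\preceq p\preceq0$, such that the following
holds. With
\[
 B=\frac b{\nu^2-\frac14},\qquad \sX=A\sS+B+\bar A\sS^{-1},\qquad
 \sZ=[\sX,\zeta],
\]
the operators $\zeta^i\sZ^\epsilon\sX^j$, $i,j\ge0$,
$\epsilon\in\{0,1\}$, form a basis of $\cA$.
\end{lemma}

\begin{proof}
\emph{Local conditions.}
We have $\iota\Lambda_p^+=\Lambda_{-p}^-$. If $2p\in\Z$, the involution
$\iota_p=\sS^{-2p}\iota$ exchanges $\Lambda_p^+$ and $\Lambda_p^-$ and
changes the sign of $\nu-p$. Every $M=\sum m_j\sS^j\in\cA$ satisfies
\begin{equation}\label{eq:local}
 \begin{aligned}
 (m_j+m_{-2p-j}\,\iota_p)\sS^j\Lambda'_{p+j}&\subset\Lambda'_p
 &&(p+j\ne0),\\
 m_j\sS^j(\Lambda_0^+\cap W)&\subset\Lambda'_p&&(p+j=0),
 \end{aligned}
\end{equation}
where the term with $\iota_p$ is absent if $2p\notin\Z$. To see this, take
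$v\in\Lambda'_{p+j}$. Let $\pi$ be a polynomial that equals $1$ to high
order at $p+j$ and vanishes to high order at the other points of a
sufficiently large finite set. Then $(1+\iota)\pi v\in\cN'$. On applying
$M$, only the displayed terms survive modulo $\Lambda'_p$. If $p+j=0$, use
$\pi v$ with $v\in\Lambda_0^+\cap W$ and $\pi$ even.

\emph{Integer and half-integer points.}
Let $2p\in\Z$ and $\varepsilon=\nu-p$, and write $f^*$ for $f$ with the
sign of $\varepsilon$ changed. Let $\cO_p$ be the ring of operators
$\xi=f_0+f_1\iota_p$, with $f_i\in\C(\nu)$, that preserve $\Lambda_p^-$.
Since $[\varepsilon,\xi]=2\varepsilon f_1\iota_p$ lies in $\cO_p$,
\eqref{eq:nondiv} gives $\varepsilon f_0\in O_p$. Hence $f_0+f_0^*\in O_p$, and
\[
 f_1f_1^*-f_0f_0^*=\xi^2-(f_0+f_0^*)\xi\in O_p .
\]
So $f_0$ and $f_1$ are both regular at $p$, or both have simple poles with
residues equal up to sign. Let $m(p)$ be the least order of $f_1$ at $p$;
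it depends only on $p$ modulo $\Z$. If $m(p)\ge0$, then
$\varepsilon^{m(p)}\iota_p\in\cO_p$. Otherwise $m(p)=-1$, and $\cO_p$
contains $\iota_p$ and one of the operators $\varepsilon^{-1}(1\pm\iota_p)$.

There are integers $e_-,e_+$ with sum $m(0)$ such that
\begin{equation}\label{eq:zero}
 \nu^{e_-}(\Lambda_0^+\cap W)\subset\Lambda_0^-,\qquad
 (1+\iota)\nu^{e_+}\Lambda_0^+\subset\Lambda_0^+ .
\end{equation}
If $m(0)\ge0$, take $(e_-,e_+)=(0,m(0))$. Otherwise take $(0,-1)$ or
$(-1,0)$, according as $\cO_0$ contains $\nu^{-1}(1-\iota)$ or
$\nu^{-1}(1+\iota)$. Neither integer can be lowered. Indeed, composing the
inclusions for any such pair gives $\nu^{e_-+e_+}(\iota\pm1)\in\cO_0$,
whence $e_-+e_+\ge m(0)$.

\emph{The operator $\sX$.}
Let $A$ have order $e_-$ at $-1$, order $m(-\frac12)$ at $-\frac12$, order
$e_+$ at $0$, and order $d^+(p)$ at the other points with
$-1\prec p\prec0$. Let it have no further finite zeros or poles. Choose $b$
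so that $B+A\iota_{-1/2}\in\cO_{-1/2}$; one can take $b=0$ unless
$m(-\frac12)=-1$. For $v\in\cN'$, these choices give
$A\sS v\in\Lambda'_p$ for $p\ne0,-\frac12$, together with
\[
 (A\sS+B)v=(A\iota_{-1/2}+B)v\in\Lambda'_{-1/2},\qquad
 (1+\iota)A\sS v\in\Lambda'_0 .
\]
Hence the invariant element $\sX v=(1+\iota)A\sS v+Bv$ lies in every
$\Lambda'_p$, and $\sX\in\cA$.

\emph{Spanning.}
Let $M\in\cA$ have highest term $m_j\sS^j$ with $j\ge1$, and put
$A_j=A(\nu)\cdots A(\nu+j-1)$. We claim that $m_j/A_j$ is a polynomial.
If $p$ and $p+j$ lie strictly on one side of zero, the term with $\iota_p$
in \eqref{eq:local} vanishes, since $|2p+j|>j$. So $m_j$ is regular at $p$,
where $A_j$ is a unit. If $p\prec0\prec p+j$, then \eqref{eq:local} bounds
the order of $m_j$ below by $d^+(p)$, or by $m(p)$ when $2p\in\Z$. If
$p+j=0$ or $p=0$, the minimality in \eqref{eq:zero} gives the bound $e_-$
or $e_+$. In each case the bound is the order of $A_j$ at $p$.

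The highest coefficients of $\zeta^i\sX^j$ and $\zeta^i\sZ\sX^{j-1}$ are
$\nu^{2i}A_j$ and $\nu^{2i}(2\nu+1)A_j$. They form a basis of $\C[\nu]A_j$.
Induction on $j$ and $\cA\cap\C(\nu)=\C[\zeta]$ finish the proof.
\end{proof}

\begin{lemma}\label{lem:rel}
In case \textup{(D)}, put $X=\sX^\sharp$ and $Z=[H,X]=\sZ^\sharp$. There
are polynomials $R_1,R_2$ such that
\begin{equation}\label{eq:rel}
 \begin{gathered}
 {[H,Z]}=2(HX+XH)-X-4b,\qquad [X,Z]+2X^2=R_1(H),\\
 Z^2-4XHX+X^2+8bX=R_2(H).
 \end{gathered}
\end{equation}
With $C(\nu)=A(\nu)A(-\nu-1)$ and $s=\nu+\frac12$,
\begin{equation}\label{eq:Pi}
 16\nu(\nu+1)s^2C(\nu)=\Pi(s):=
 4b^2+s^2\bigl((2\nu-1)R_1(\nu^2)-R_2(\nu^2)\bigr).
\end{equation}
Thus $\Pi$ is a nonzero polynomial of degree $2N$, where $N=\deg A+2$, and
its zeros satisfy $|\operatorname{Re}s|\le\frac12$.
\end{lemma}

\begin{proof}
We have $\sZ=(2\nu+1)A\sS-(2\nu-1)\bar A\sS^{-1}$. The first relation
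follows from $(2\nu\pm1)^2=2\nu^2+2(\nu\pm1)^2-1$ and $(4\nu^2-1)B=4b$.
In $[\sZ,\sX]+2\sX^2$ and $\sZ^2-4\sX\zeta\sX+\sX^2+8b\sX$, all terms of
nonzero shift cancel. These operators therefore lie in $\C[\zeta]$. They are
\begin{equation}\label{eq:R12}
 \begin{aligned}
 R_1(\nu^2)&=4(\nu+1)C(\nu)-4(\nu-1)C(\nu-1)+2B^2,\\
 R_2(\nu^2)&=-4(2\nu+1)(\nu+1)C(\nu)-4(2\nu-1)(\nu-1)C(\nu-1)+4bB .
 \end{aligned}
\end{equation}
Eliminating $C(\nu-1)$ gives \eqref{eq:Pi}. The location of the zeros
follows from Lemma~\ref{lem:D}.
\end{proof}

\subsection{Reduction to standard operators}
We use three facts about a nonzero locally nilpotent derivation of a
commutative domain over $\C$; see also \cite[Section~1.3]{essen}. First,
its kernel contains every factor of each of its nonzero elements. Second,
if it extends to a derivation of an integral extension domain, the
extension is locally nilpotent \cite{vasconcelos}. Third, on $\C[u,v]$ its
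kernel is $\C[w]$, where $w$ is one of two generators of $\C[u,v]$
\cite{rentschler}.

By Lemma~\ref{lem:darboux}, $\cA^\sharp$ contains nonconstant functions.
The commutator with a function is locally nilpotent. Hence, for each
filtration used below, the Poisson bracket with its leading form is
locally nilpotent on the associated graded algebra.

\begin{lemma}\label{lem:plane}
Let $f\in\C[u,v]$ be nonconstant and homogeneous for some positive
weights. Suppose that $f_u\partial_v-f_v\partial_u$ preserves a subalgebra
over which $\C[u,v]$ is integral, and is locally nilpotent on it. Then,
after possibly exchanging $u$ and $v$, we have $f=c(u-c'v^\mu)^i$ with
$\mu\ge1$.
\end{lemma}

\begin{proof}
By the second and third facts, $f$ is a polynomial in a generator $w$. Its
factors $w-c_j$ are homogeneous, so they all vanish at the origin and
coincide. A generator has a nonzero linear term. A homogeneous polynomial
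containing the monomial $u$ is a multiple of some $u-c'v^\mu$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Suppose that the algebra of a triple $(h,Y,G)$ contains a nonconstant
function $f$. Write $r,r_Y,r_G$ for the orders of $h,Y,G$.
\begin{enumerate}[label=(\roman*)]
\item If $r_Y\ge r_G>0$, then $r=mr_G$ and $r_Y=\mu r_G$, where $m\ge1$ and
$\mu=m\ell-1$. For some $j\ge1$, the basis elements of highest order in $f$
include $Y^j$ and $G^{\mu j}$. Some $G$-move with exponent $m$ lowers $r$.
\item After finitely many moves, $Y$ or $G$ is a function $z$. Up to a flip
and conjugation by a function, that triple is standard. The functions in
the algebra are the polynomials in $z$, or the Laurent polynomials if $\ell=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Give $h,Y,G$ any positive weights such that $YG$ and $h^\ell$ have the
same weight. After rescaling, the associated graded algebra is
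$\C[u^\ell,uv,v^\ell]$, with $Y,h,G$ corresponding to the three generators.
Commutators lower the weight by that of $h$, and the induced bracket is a
multiple of the Jacobian. So Lemma~\ref{lem:plane} applies to the leading
form of $f$.

Now take the orders as weights; here $r\ge1$ because $[h,Y]=Y$. Principal
symbols give a homomorphism on the graded algebra. It annihilates the
leading form of $f$, which is therefore not a monomial. As $r_Y\ge r_G$,
this form is $c(u-c'v^\mu)^i$ with $c'\ne0$ and $r_Y=\mu r_G$. The monomials
$u^i$ and $u^{i-1}v^\mu$ lie in $\C[u^\ell,uv,v^\ell]$, so $i=j\ell$ and
$\mu+1=m\ell$. Since $r_Y+r_G=\ell r$, we get $r=mr_G$. Multiplying the
leading form by $v^{j\ell}$ gives $c(uv-c'v^{m\ell})^{j\ell}$. Hence
$h-c''G^m$ has order less than $r$ for some $c''\ne0$.

(ii) Use a $G$-move when $r_Y\ge r_G>0$, and the flipped version of (i)
when $r_G>r_Y>0$. The process stops because $r$ decreases. After a flip we
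may assume that $Y=z$ is a function. Then $[h,z]=z$ shows that $z$ is
nonconstant and that $h-\theta_z$ is a function, which a conjugation
removes. Finally $G=z^{-1}a(h)=G_0$. The last assertion follows from the
grading by powers of $z$, since $G_0^j$ has order $j\ell$.
\end{proof}

\begin{lemma}\label{lem:Dtypes}
In case \textup{(D)} we have $N\le3$. Up to conjugation by a function and a
scaling of $X$, the pair $(H,X)$ has type $D_2$ if $N\le2$ and type $D_3$
if $N=3$. The functions in $\cA^\sharp$ are the polynomials in $z$. In the
two cases, respectively,
\begin{equation}\label{eq:Pi23}
 \Pi=4cs^4+(4c_0-c)s^2+4b^2,\qquad
 -\Pi=s^6+2a_2s^4+(a_2^2-4a_0)s^2-a_1^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{(i) The case $N\ge4$.}
Filter $\cA$ by the largest degree in $\nu$ of the coefficients of the
$\sS^j$. The induced bracket is $\{\sS,\nu\}=\sS$. Scale $A$ so that
$A\sim\nu^{N-2}$, put $k=2N-4$, and substitute $\nu=uv$,
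$\sS=(u/v)^{N-2}$. The bracket becomes a multiple of the Jacobian, and the
leading forms of $\zeta,\sX,\sZ$ become
\[
 u^2v^2,\qquad u^k+(-1)^Nv^k,\qquad 2uv\bigl(u^k-(-1)^Nv^k\bigr).
\]
They generate the graded algebra, because the basis of Lemma~\ref{lem:D}
has independent leading forms. The ring $\C[u,v]$ is integral over this
algebra. By Lemma~\ref{lem:plane}, the leading form of a nonconstant
function is a power of a linear form. It is invariant under
$(u,v)\mapsto(\omega u,\omega^{-1}v)$ for $\omega^k=1$, and under
$(u,v)\mapsto(iv,iu)$. For $k\ge4$ these maps have no common invariant
line, a contradiction.

\emph{(ii) The case $N\le2$.}
Here $C(\nu)$ has a finite limit $c/4$ at infinity. By \eqref{eq:R12},
$R_1=2c$ and $R_2(H)=-4cH+\mathrm{const}$. Give $X,Z,H$ the weights $0,1,2$.
By \eqref{eq:rel} and Lemma~\ref{lem:D}, the graded algebra is the domain
$\C[X,Z,H]/(Z^2-4(X^2-c)H)$, with
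\[
 \{H,X\}=Z,\qquad\{Z,X\}=2(X^2-c),\qquad\{H,Z\}=4XH .
\]
Suppose that a function in $\cA^\sharp$ has leading form
$F=\pi(X)Z^\epsilon H^i$ of positive weight. The derivation
$\Delta=\{F,\cdot\}$ is locally nilpotent, $\Delta F=0$ and $\Delta X\ne0$.
So no power of $F$ has a factor $X-c'$. This forces $\pi$ to be constant
and $\epsilon=0$. But for $F=H^i$ we have $\Delta H=0$ and
$\Delta^2X=4i^2H^{2i-1}X$, which contradicts nilpotence.

Thus every function in $\cA^\sharp$ is a polynomial in $X$, and $X=z$ is
itself a function. The second relation in \eqref{eq:rel} reads
$[[H,z],z]=2(z^2-c)$. After a conjugation,
$H=(z^2-c)\partial_z^2+z\partial_z+v$ for a function $v$. Then
\[
 Z^2-4zHz+z^2=-4cH-2c-4(z^2-c)v .
\]
The third relation gives $(z^2-c)v=2bz+c_0$ and $R_2(H)=-4cH-2c-4c_0$.
This yields the first formula in \eqref{eq:Pi23}, and $\Pi\ne0$ gives
$(b,c,c_0)\ne(0,0,0)$.

\emph{(iii) The case $N=3$.}
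Scale $X$ so that $C\sim-\nu^2/16$. By \eqref{eq:R12}, $R_1(H)=-H-\beta$ for
a constant $\beta$, and $R_2$ is monic of degree two. Put
\[
 h=X,\qquad Y=\tfrac12(H+2h^2+\beta-Z),\qquad G=\tfrac12(H+2h^2+\beta+Z).
\]
Then $H=Y+G-2h^2-\beta$. The second relation in \eqref{eq:rel} says that
$[h,Y]=Y$ and $[h,G]=-G$. The other two become
\[
 \begin{aligned}
 GY-YG&=4h^3+(2\beta+\tfrac12)h+2b,\\
 2(GY+YG)&=4h^4+(5+4\beta)h^2+8bh+(H+\beta)^2+2(H+\beta)-R_2(H).
 \end{aligned}
\]
The last three terms form a polynomial of degree at most one in $H$ that
commutes with $h$, hence a constant. So $YG=a(h)$ with
$a(h+\frac12)=h^4+a_2h^2+a_1h+a_0$, where $a_2=\beta-\frac14$ and $a_1=2b$.
Moreover $R_2(H)=(H+\beta)^2+2(H+\beta)-\beta-4a_0$, which gives the second
formula in \eqref{eq:Pi23}. The triple generates $\cA^\sharp$, and
Lemma~\ref{lem:reduce} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
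Let $\psi$ be bispectral. By Lemmas~\ref{lem:A}, \ref{lem:reduce} and
\ref{lem:Dtypes}, there are functions $z$ and $g$ such that $g\sigma$ is a
source in the variable $z$, with operator $gHg^{-1}$. The functions in
$\cA^\sharp$ are the polynomials, or Laurent polynomials, in $z$. Since
$f\cF_0\subset\cA^\sharp$, we get $\KK=\C(z)$. The algebra
$g\cA^\sharp g^{-1}$ contains a first-order operator of
$\C(z)[\partial_z]$. Hence $g\cR g^{-1}=\C(z)[\partial_z]$, and
Lemma~\ref{lem:darboux} gives \eqref{eq:main}.

As $f\Theta^m\in\cA^\sharp$ for every $m$, the rational function $\Theta$
of $z$ has no finite poles, except possibly at zero when $\ell=0$. So
$\Theta=J_0^\sharp$ for some $J_0\in\cA$. Replacing $f_2$ by $f_2\Theta$ in
\eqref{eq:exchange} inserts a factor $J$. Therefore $J_0$ and $J$ have the
same extreme shifts.

Conversely, the Fourier algebra of a source contains $z$ and a first-order
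operator with polynomial coefficients, namely $\theta_z$ or $[H,z]$. In
particular a source is bispectral. If $K'K=\pi(H)$, there are nonconstant
$f_1,f_2\in\C[z]$ such that $f_1K$ and $K'f_2$ lie in this algebra. By
Lemma~\ref{lem:fourier}(iv), $\rho K\sigma$ has a recurrence for $f_1f_2$.
It also has the eigenoperator $KK'$. Changes of variable and gauge factors
preserve \eqref{eq:bisp}.
\end{proof}

\subsubsection*{Existence of sources of type $D$}
Every pair $(H,X)$ of type $D_2$ or $D_3$ satisfies \eqref{eq:rel}, with
the polynomials $R_1,R_2$ found above. This is a direct computation in
type $D_2$; in type $D_3$, reverse the steps of (iii). Let $Hf=\nu^2f$ for a
number $\nu\ne0,\pm\frac12$, and put
\begin{equation}\label{eq:split}
 f_\pm=\frac{(2\nu\mp1)(X-B(\nu))f\pm Zf}{4\nu}.
\end{equation}
Then $Xf=f_++B(\nu)f+f_-$, and the first relation gives
$Hf_\pm=(\nu\pm1)^2f_\pm$. If $2\nu\notin\Z$, apply the other two relations
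to $f$ and take the components with eigenvalue $\nu^2$. The result is
\eqref{eq:R12}, with $(f_+)_-$ and $(f_-)_+$ in place of $C(\nu)f$ and
$C(\nu-1)f$. Hence $(f_+)_-=C(\nu)f$, with $C$ defined by \eqref{eq:Pi}.
For generic $\nu$, iterating $f\mapsto f_+$ therefore produces a source.

\section{The polynomial case}\label{sec:poly}

Write $\theta=x\partial$ and $\vartheta=x(\partial-1)$. Below, $q$ is a
polynomial with $q(0)=0$, possibly zero. A \emph{polynomial source} is one
of the following families $(Q_n)$, taken in large degrees, with its
eigenoperator $H$ and a ring $\cR_Q$.
\begin{enumerate}[label=(\roman*)]
\item The Jacobi polynomials, with $\cR_Q=\C(x)[\partial]$.
\item The Bessel polynomials of nonzero scale, with $\cR_Q=\C(x)[\partial]$.
\item For $k\ge1$ and a polynomial $w\ne0$, put $G=\partial^kw(\theta)$ and
\[
 Q_n=e^{q(G)}x^n,\qquad H=\theta+kGq'(G),\qquad\cR_Q=\C(x^k)[\theta].
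\]
\item For $k\ge2$ and $\alpha\in\C$, put
$U=(\vartheta+\alpha+1)(1-\partial)^k$, $G=e^{-\ad U/k}(x^k)$, and
\[
 Q_n=e^{q(G)}U^n1,\qquad H=\frac{U-\vartheta-\alpha-1}k+Gq'(G),\qquad
 \cR_Q=\C(x^k)[\vartheta].
\]
\item For $4\alpha+\beta+\gamma=3$, the monic eigenpolynomials of
\[
 H=x^2+(\partial-1)^2(\vartheta-\beta)(\vartheta-\gamma)
 -2(\vartheta+\alpha)^2,\qquad\cR_Q=\C(x^2)[\vartheta].
\]
\end{enumerate}
In (iii) and (iv) the operator $G$ lowers degrees, so the exponentials are
finite sums. For $k=1$, (iii) gives Horozov's families \cite{horozov}, which
include the canonical basis and the Hermite and Laguerre polynomials. In
(iv), the $U^n1$ are multiples of Konhauser's polynomials
$Y_n^\alpha(x;k)$ \cite{konhauser}. We know no earlier occurrence of (v).

\begin{theorem}\label{thm:poly}
Let $(P_n)$ be monic polynomials with $\deg P_n=n$, given for large $n$.
The following conditions are equivalent.
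\begin{enumerate}[label=(\alph*)]
\item For all large $n$, $P_n$ is an eigenfunction of a fixed nonscalar
differential operator with rational coefficients, and
\[
 \Theta(x)P_n(x)=\sum_{j=-d}^db_j(n)P_{n+j}(x),
\]
for a fixed nonconstant polynomial $\Theta$, a fixed $d$, and complex
numbers $b_j(n)$.
\item After an affine change of $x$, for all large $n$,
\[
 P_n(x)=\rho(n)f(x)KQ_{n+n_1}(x),
\]
where $Q$ is a polynomial source, $K\in\cR_Q$ is a Darboux factor of its
operator $H$, $\rho$ and $f$ are rational functions, and $n_1\in\Z$.
\end{enumerate}
Given \textup{(a)}, the source can be chosen so that $\Theta\in\cR_Q$.
\end{theorem}

For $\Theta=x$ the last assertion leaves (i), (ii), and (iii) with $k=1$.
These are the sources of \cite{cs,castillo}.

We keep the notation of Section~\ref{sec:proof}, and use the reduction
chosen in Lemma~\ref{lem:reduce}(ii). For $D=M^\sharp\in\cA^\sharp$, let
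$\deg D$ be the largest shift of $M$, in powers of $T$. Put $t=\deg z$. In
the next lemma we omit the conjugation by $g$.

\begin{lemma}\label{lem:short}
Suppose that the source has type $A$ with $\ell\ge1$, or type $D_3$. Let
$(\theta_z,z,G_0)$ be the final standard triple, with polynomial $a$.
\begin{enumerate}[label=(\roman*)]
\item If $\ord H>1$, the only finite singular point of an equation
$Hy=cy$ is $z=0$. It is regular, and each exponent is a root of $a$ plus a
nonnegative integer.
\item If $0<t\le\ell$, one of the following holds, where $q_1(0)=0$.
\begin{enumerate}[label=(\alph*)]
\item The type is $A$, $t=\kappa$, $\deg\theta_z=0$ and $H=\theta_z+q_1(G_0)$.
\item The type is $A$, $t=\ell-1\ge2$, $\deg\theta_z=1$ and
$H=h_1+q_1(G)$. Here $h_1=-\theta_z+cG_0$ has degree zero, and
$G=e^{-c\ad G_0}(z)$.
\item The type is $D_3$, no moves occur, $t=2\kappa$ and $\deg\theta_z=\kappa$.
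\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The last move fixes an operator of positive order, which must be $G_0$.
Before each move, the symbol of $h$ is proportional to a power of the
symbol of the fixed operator. Also $YG$ and $h^\ell$ have proportional
symbols. Working backwards, all symbols in the earlier triples are
proportional to powers of the symbol of $G_0$. The same holds for $H$; in
type $D_3$, note that $\max(r_Y,r_G)>2r$. Hence
\[
 H=c_1G_0^j+\sum_{i>-j}z^i\pi_i(\theta_z),\qquad
 j\ge1,\quad c_1\ne0,\quad\deg\pi_i<j\ell .
\]
Since $G_0^j=z^{-j}a(\theta_z)\cdots a(\theta_z-j+1)$, this proves (i).

(ii) In type $A$ the initial triple has degrees $0,\kappa,-\kappa$, and
$G$-moves preserve them. For such a triple, $\pi(h)Y^j$ has degree
$j\kappa$ for every polynomial $\pi\ne0$. If only $G$-moves occur, the
final function is $Y$, since $t>0$. This gives (a).

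Otherwise we reach a triple with these degrees and $0<r_Y<r_G$. By
Lemma~\ref{lem:reduce}(i), the terms of highest order in $z$ include $G^j$
and $Y^{\mu j}$, where $\mu=m\ell-1\ge2$. So $\kappa\mu j\le t\le\ell$.
This forces $\ell\ge3$ and $m=j=\kappa=1$. Thus $r=r_Y$, and $z$ is a
multiple of $G$ plus a polynomial expression in $h$ and $Y$. The next
$Y$-move preserves this form and makes $r<r_Y$. Any further move would
therefore be a $G$-move, and $z$ would contain a power $G^i$ with
$i\ge\ell-1\ge2$. So the reduction stops. The final triple is a flipped
standard triple, and (b) follows.

In type $D_3$, the operators $h,Y,G$ correspond to difference operators
whose coefficients have degrees at most $1,2,2$ in $\nu$. The highest term
for both $Y$ and $G$ is $A(\nu)A(\nu+1)\sS^2$, of degree two. Give $h,Y,G$
the weights $1,2,2$. By Lemma~\ref{lem:plane}, the leading form of $z$ is a
power of a linear form and lies in $\C[u^4,uv,v^4]$. So it is a multiple of
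$Y^i$ or $G^i$. Terms of smaller weight cannot cancel its coefficient of
$\sS^{2i}$, and hence $t\ge2i\kappa$. If a move occurred, then $i\ge3$ by
Lemma~\ref{lem:reduce}(i), contrary to $t\le4$. This gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Assume (a), and expand the eigenoperator at infinity as
$\sum_ix^{-i}\pi_i(\theta)$, with polynomials $\pi_i$. We argue as in
\cite[Lemma~3.1]{cs}. Comparison of degrees shows that only $i\ge0$ occur
and that $\lambda=\pi_0$ is nonconstant. The coefficient of $x^{n-i}$ in
$P_n$ is obtained from the preceding ones by dividing by
$\lambda(n)-\lambda(n-i)$. So it is rational in $n$, and so are the
$b_j(n)$. Thus $P$ is bispectral.

The operators in $\cF$ send every $P_n$ of large degree to a polynomial. By
Cramer's rule their coefficients are rational. Hence $z$ and $g'/g$ are
rational. The $\sigma_n=\rho_1K_1P_n$ are rational functions of degree
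$n+\mathrm{const}$, with leading coefficients rational in $n$. So
$\deg D$ is the amount by which $D$ raises degrees at infinity.

In each case we shall write $g\sigma_n=g_0\widetilde Q_n$, where $f=g_0/g$
is rational and $\widetilde Q_n$ is a polynomial eigenfunction of the
operator of a polynomial source. Eigenpolynomials of large degree are
unique up to scalars. In each case $f^{-1}\cR f\subset\cR_Q$, so
$P=\rho K\sigma$ gives (b), and $\Theta\in\cR_Q$.

\emph{Order one.}
Since $\Theta$ is a polynomial in $x$ and a Laurent polynomial in $z$,
either $z$ or $1/z$ is a polynomial in $x$. If $\ord H=1$, then $g\sigma_n$
is a multiple of $z^{\pm\nu}$. The ratio $\sigma_{n+1}/\sigma_n$ is then a
multiple of $z^{\pm1/\kappa}$, and it is rational of degree one at
infinity. After a translation, $z^{\pm1}$ is a multiple of $x^\kappa$. This
is (iii) with $q=0$.

\emph{Ramification.}
Now let $\ord H>1$. Then $z$ is a polynomial of degree $t$. Any $t$
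consecutive $\sigma_n$ have distinct degrees modulo $t$, so they form a
basis of $\C(x)$ over $\C(z)$. Suppose $z-z_0=\xi^e$ in a local coordinate
$\xi$, where $z_0$ is an ordinary or regular singular point of $H$. Then
$g$ is $\xi^\eta$ times a unit, for some $\eta$. By the basis property,
each of the classes
\begin{equation}\label{eq:classes}
 (\eta+j)/e+\Z,\qquad0\le j<e,
\end{equation}
occurs among the powers of $z-z_0$ in some $g\sigma_n$. The part of a
solution that belongs to one class is again a solution. So each class
contains an exponent at $z_0$. In particular, $e=1$ over ordinary points.

\emph{Types $A$ and $D_3$.}
By Lemma~\ref{lem:short}(i), zero is the only possible finite critical
value of $z$. After a translation, $z$ is a multiple of $x^t$. Moreover
$g\sigma_n=x^\eta e^{\chi(x)}\widetilde Q_n$, with a polynomial $\chi$ and
Laurent polynomials $\widetilde Q_n$. Adjust $\eta$ by an integer so that
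$\eta/t$ is the root of $a$ of least real part in $(\eta+\Z)/t$. Then the
$\widetilde Q_n$ are polynomials.

The real parts of two roots of $a$ differ by at most one. In type $A$ this
is Lemma~\ref{lem:A}. In type $D_3$, the second polynomial in
\eqref{eq:Pi23} is the resolvent of $a(h+\frac12)$: its zeros are the sums
of two roots of that quartic. So differences of roots of $a$ are
differences of zeros of $\Pi$, and Lemma~\ref{lem:rel} applies.

By \eqref{eq:classes}, the numbers $(\eta+j)/t$, $0\le j<t$, are therefore
roots of $a$. In particular $t\le\ell$. Put
$\vartheta_\chi=x(\partial+\chi')$. On the $\widetilde Q_n$, the standard
triple acts by
\[
 \frac{\vartheta_\chi+\eta}t,\qquad z,\qquad
 (\partial+\chi')^tw(\vartheta_\chi),\qquad\deg w=\ell-t .
\]
The first operator has degree $\deg\chi$. We go through the cases of
Lemma~\ref{lem:short}(ii).

In case (a), $\chi$ is constant and we obtain (iii) with $k=t$.

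In case (b), scale $x$ so that $\chi=-x$. Since $w$ is linear, $G_0$ acts
as a multiple of $U$, with $k=t$ and a suitable $\alpha$. The condition
$\deg h_1=0$ gives $h_1=(U-\vartheta)/k+\mathrm{const}$. We obtain (iv).

In case (c), $\kappa\le2$, and the roots of $a$ have sum $2$. If
$\kappa=1$, scale $x$ so that $z=x^2/4$, and write the other two roots as
$(\eta+\beta)/2$ and $(\eta+\gamma)/2$. Then $4\eta+\beta+\gamma=3$. The
term of degree two in $4H$ is $(1-\chi'^2)^2x^2$, and it must vanish. After
a change of sign of $x$ we have $\chi'=-1$, and $4H$ is the operator in (v)
plus a constant. If $\kappa=2$, then $\eta=\frac12$. With $z=x^4/16$ we get
\[
 16H=\bigl((\partial+\chi')^2-x^2\bigr)^2+\mathrm{const}.
\]
Degree zero forces $\chi'=\pm x$. This is the Hermite case of (iii), with $k=1$.

\emph{Type $D_2$ with $c\ne0$.}
Scale $z$ so that $c=1$. The exponents at $z=\pm1$ are $\frac14+\frac\mu2$
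and $\frac14-\frac\mu2$, where $\mu^2=\frac14-c_0\mp2b$. By
\eqref{eq:Pi23}, $\mu$ is a difference of two zeros of $\Pi$, so
$|\operatorname{Re}\mu|\le1$. At a critical point of $z$,
\eqref{eq:classes} gives $e=2$ and $\mu\in\frac12+\Z$. Hence
$\mu^2=\frac14$, and $2bz+c_0$ vanishes there.

It follows that $\varphi=(z^2-1)/z'^2$ is a quadratic polynomial in $x$
with simple zeros. In the variable $x$, the equation has regular singular
points at these zeros and at infinity, and no other singular points. Let
$g_0$ be the product of powers of the two linear factors of $\varphi$,
using at each zero the lowest exponent congruent to that of $g$. Then
$g\sigma_n/g_0$ is a polynomial, and conjugation by $g_0$ gives a Jacobi
operator.

\emph{Type $D_2$ with $c=0$.}
Again $z$ is a multiple of $x^t$, and $H=\theta_z^2+2b/z+c_0/z^2$. If
$c_0\ne0$, the two formal solutions at zero lie in
$e^{\pm\gamma/z}z^{\eta_\pm}\C[[z]]$. If $c_0=0$, they lie in
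$e^{\pm\gamma/\sqrt z}z^{1/4}\C[[\sqrt z]]$. In both cases $\gamma\ne0$.
All $g\sigma_n$ have the same exponential factor. So the ratios of the
$\sigma_n$ lie in $\C((z))$ or $\C((\sqrt z))$, respectively. The basis
property and the rationality of $g'/g$ give $t=1$ in the first case and
$t=2$ in the second. Let $g_0=x^\eta e^{\gamma'/x}$ be the leading factor
of that formal solution. Then $g\sigma_n/g_0$ is a polynomial, and
conjugation by $g_0$ gives a Bessel operator of nonzero scale. This proves (b).

\emph{Sufficiency.}
Put $z=x$ in (i)--(ii), $z=x^k$ in (iii)--(iv), and $z=x^2$ in (v). By the
last paragraph of the proof of Theorem~\ref{thm:main}, it suffices to show
that $z$ acts on $Q$ by a finite recurrence. Then $[H,z]$ in (i)--(ii),
and $\theta$ or $\vartheta$ in (iii)--(v), supplies the first-order operator.

For (i) and (ii) this is classical. For (iii), the triple
$(\theta/k,x^k,G)$ acts on monomials by shifts, and $e^{\ad q(G)}$ is an
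automorphism of its algebra. For (iv), $(-(\vartheta+\alpha+1)/k,U,x^k)$
is a triple, and $e^{-\ad U/k}$ carries it to $(h,U,G)$ with
$h=(U-\vartheta-\alpha-1)/k$. These three operators have polynomial
coefficients and degrees $0,1,-1$, and $h1=0$. So they act on the $U^n1$ by
shifts, and the same argument applies. In both cases $z$ and the stated
first-order operator belong to the algebra of the triple.

For (v), take the triple
\[
 h=\tfrac12(\vartheta+\alpha),\qquad Y=\tfrac14x^2,\qquad
 G=\tfrac14(\partial-1)^2(\vartheta-\beta)(\vartheta-\gamma).
\]
Its operator of type $D_3$ is $H/4+\mathrm{const}$. Expanding, and using
$4\alpha+\beta+\gamma=3$, one finds that this operator sends $x^n$ to
$(n+\alpha)^2x^n$ plus lower terms. For large $n$, the polynomials
$(Q_n)_\pm$ of \eqref{eq:split} are therefore multiples of $Q_{n\pm1}$. So
$h$ acts by a three-term recurrence. Since $Y$ is a polynomial expression
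in $h$ and $H$, multiplication by $x^2$ has a five-term recurrence.
\end{proof}

\section{Recurrences for multiplication by the variable}\label{sec:rec}

\begin{theorem}\label{thm:rec}
Let $\psi_n$ be nonzero eigenfunctions of a differential operator, with
pairwise distinct eigenvalues $\lambda_n$. Suppose that, for all large $n$,
\[
 x\psi_n=\psi_{n+1}+\sum_{j=0}^db_j(n)\psi_{n-j},
\]
with arbitrary complex numbers $b_j(n)$. Then $\psi$ is bispectral, and
\eqref{eq:main} holds with one of the following sources.
\begin{enumerate}[label=(\roman*)]
\item $H=\pm\theta_z$, and $x$ is a Laurent polynomial in $z$.
\item $H=\theta_z+q(z^{-1}a(\theta_z))$ with $1\le\deg q\deg a\le d+1$,
and $z$ is an affine function of $x$.
\item $H$ has type $D_2$, and $z$ is an affine function of $x$.
\end{enumerate}
In particular, for a three-term recurrence, $\psi$ is a Darboux transform
of a source of order at most two.
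\end{theorem}

\begin{proof}
Work with formal series in $T^{-1}$ whose coefficients are sequences
defined for large $n$. Let $J$ be the recurrence operator and $r$ the
differential order. The $\psi_n$ are independent, so
$\ad_J^{r+1}\lambda=0$. The coefficient of $T^{r+1}$ shows that $\lambda_n$
is a polynomial in $n$.

Successive summations give a series $\Phi=1+\sum_{i\ge1}w_i(n)T^{-i}$ with
$J\Phi=\Phi T$. Write $\Phi^{-1}\lambda\Phi=\lambda+\sum_{i\ge1}\pi_i(n)T^{-i}$.
This series is annihilated by $\ad_T^{r+1}$, so each $\pi_i$ is a
polynomial. With $w_0=1$, comparison of coefficients gives
\[
 (\lambda(n)-\lambda(n-i))w_i(n)=\sum_{j<i}w_j(n)\pi_{i-j}(n-j).
\]
Hence the $w_i$ are rational, and so are the coefficients of
$J=\Phi T\Phi^{-1}$. Thus $\psi$ is bispectral.

Apply Theorem~\ref{thm:main} with $\Theta=x$. Type $A$ with $\ell=0$ gives
(i). Otherwise $x$ is a polynomial in $z$ with $\deg x=1$. So $t=1$, and
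$z$ is affine in $x$. Type $D_2$ gives (iii). In the remaining types only
case (a) of Lemma~\ref{lem:short}(ii) is possible, with $\kappa=1$. If
$q_1=0$ we have (i). If not, the identity $zG_0=a(H-q_1(G_0))$ shows that
the smallest shift of $z$ is $1-\ell\deg q_1$. By Theorem~\ref{thm:main}
this is at least $-d$, which gives (ii).
\end{proof}

\section{Concluding remarks}\label{sec:end}

The last section of \cite{cs} shows that the eigenpolynomials of
$x\partial+x\partial^3$ have no finite recurrence for $x$. They belong to
our classification. The operator equals $\theta+G$ with
$G=\partial^2(\theta-2)$, so they form family (iii) with $k=2$ and have a
recurrence for $x^2$.

Family (v) cannot be omitted from Theorem~\ref{thm:poly}. A Darboux
transformation preserves the ratio of the order of an eigenoperator to the
degree of its eigenvalue. For generic values of the spectral parameter it
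also preserves the eigenvalues of the local monodromy. The ratio is two
for (v), and among (i)--(iv) it is two only for the Hermite and Laguerre
operators. Their monodromy has at most two eigenvalues. The exponents of
(v) at zero are $0,1,\beta,\gamma$, which give three eigenvalues when
$\beta,\gamma,\beta-\gamma\notin\Z$.

The results have two limits. First, Theorem~\ref{thm:main} assumes rational
dependence on $n$. We have removed this assumption in
Theorems~\ref{thm:poly} and \ref{thm:rec}, but not in general. Second, we
determine which Darboux factors give a recurrence for \emph{some}
multiplier, not which of them preserve a prescribed one. For polynomials
and $\Theta=x$, finer information on the factors, including the integer
conditions on the Laguerre and Jacobi parameters, is given in
\cite{cs,castillo}. It is neither used nor reproved here.

\begin{thebibliography}{99}
\bibitem{bhy96} B. Bakalov, E. Horozov and M. Yakimov, General methods for
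constructing bispectral operators, Phys. Lett. A 222 (1996), 59--66.
\bibitem{bhy97} B. Bakalov, E. Horozov and M. Yakimov, Automorphisms of the
Weyl algebra and bispectral operators, arXiv:q-alg/9707018.
\bibitem{bj} V. V. Bavula and D. A. Jordan, Isomorphism problems and groups
of automorphisms for generalized Weyl algebras, Trans. Amer. Math. Soc. 353
(2001), 769--794.
\bibitem{br} J. Bell and D. Rogalski, $\Z$-graded simple rings, Trans. Amer.
Math. Soc. 368 (2016), 4461--4496.
\bibitem{bw} Yu. Berest and G. Wilson, Mad subalgebras of rings of
differential operators on curves, arXiv:math/0501191.
\bibitem{bochner} S. Bochner, \"Uber Sturm--Liouvillesche Polynomsysteme,
Math. Z. 29 (1929), 730--736.
\bibitem{castellan} S. Castellan, Automorphism groups of deformations and
quantizations of Kleinian singularities, arXiv:2309.17350.
\bibitem{castillo} K. Castillo, Polynomial eigenfunctions and recurrences of
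fixed length, arXiv:2611.16547.
\bibitem{cs} K. Castillo and B. Shapiro, The solution of the Bochner--Krall
problem, arXiv:2611.11742.
\bibitem{dixmier} J. Dixmier, Sur les alg\`ebres de Weyl, Bull. Soc. Math.
France 96 (1968), 209--242.
\bibitem{dg} J. J. Duistermaat and F. A. Gr\"unbaum, Differential equations
in the spectral parameter, Comm. Math. Phys. 103 (1986), 177--240.
\bibitem{ddi} A. J. Dur\'an and M. D. de la Iglesia, Bispectral Laguerre
type polynomials, arXiv:1905.09223.
\bibitem{essen} A. van den Essen, Polynomial Automorphisms and the Jacobian
Conjecture, Birkh\"auser, 2000.
\bibitem{fo} V. Futorny and S. Ovsienko, Galois orders in skew monoid rings,
J. Algebra 324 (2010), 598--630.
\bibitem{ggm} M. \'A. Garc\'ia-Ferrero, D. G\'omez-Ullate and R. Milson, A
Bochner type characterization theorem for exceptional orthogonal
polynomials, J. Math. Anal. Appl. 472 (2019), 584--626.
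\bibitem{glz} Ya. I. Granovskii, I. M. Lutzenko and A. S. Zhedanov, Mutual
integrability, quadratic algebras, and dynamical symmetry, Ann. Physics 217
(1992), 1--20.
\bibitem{grunbaum} F. A. Gr\"unbaum, Bispectrality and the ad-conditions,
arXiv:2603.00939.
\bibitem{gh96} F. A. Gr\"unbaum and L. Haine, Orthogonal polynomials
satisfying differential equations: the role of the Darboux transformation,
CRM Proc. Lecture Notes 9 (1996), 143--154.
\bibitem{gh97} F. A. Gr\"unbaum and L. Haine, A theorem of Bochner,
revisited, in: Algebraic Aspects of Integrable Systems, Birkh\"auser, 1997,
143--172.
\bibitem{ghh} F. A. Gr\"unbaum, L. Haine and E. Horozov, On the
Krall--Hermite and the Krall--Bessel polynomials, Int. Math. Res. Not.
(1997), 953--966.
\bibitem{gy} F. A. Gr\"unbaum and M. Yakimov, Discrete bispectral Darboux
transformations from Jacobi operators, Pacific J. Math. 204 (2002), 395--431.
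\bibitem{hi} L. Haine and P. Iliev, Commutative rings of difference
operators and an adelic flag manifold, Int. Math. Res. Not. (2000), 281--323.
\bibitem{horozov} E. Horozov, Vector orthogonal polynomials with Bochner's
property, arXiv:1609.06151.
\bibitem{hst} E. Horozov, B. Shapiro and M. Tater, In search of a higher
Bochner theorem, arXiv:1807.01558.
\bibitem{konhauser} J. D. E. Konhauser, Biorthogonal polynomials suggested
by the Laguerre polynomials, Pacific J. Math. 21 (1967), 303--314.
\bibitem{krall} H. L. Krall, Certain differential equations for Tchebycheff
polynomials, Duke Math. J. 4 (1938), 705--718.
\bibitem{levy} P. Levy, Isomorphism problems of noncommutative deformations
of type $D$ Kleinian singularities, arXiv:math/0610490.
\bibitem{ml} L. Makar-Limanov, On groups of automorphisms of a class of
surfaces, Israel J. Math. 69 (1990), 250--256.
\bibitem{rentschler} R. Rentschler, Op\'erations du groupe additif sur le
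plan affine, C. R. Acad. Sci. Paris S\'er. A 267 (1968), 384--387.
\bibitem{vasconcelos} W. V. Vasconcelos, Derivations of commutative
noetherian rings, Math. Z. 112 (1969), 229--233.
\end{thebibliography}
\end{document}
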